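\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Compactification and negative bisectional curvature]{Compactification of K\"ahler manifolds with negative bisectional curvature}
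\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Siu--Yau compactification theorem with holomorphic bisectional curvature in place of sectional curvature. A complete K\"ahler manifold of finite volume and pinched negative bisectional curvature is quasi-projective and can be compactified by finitely many points. No topological assumption is made. We also obtain a pseudoconcavity theorem for nonpositive bisectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

Yau's list of problems \cite{Ya} asks for compactifications of complete K\"ahler manifolds of finite volume and bounded curvature. The model result is due to Siu and Yau \cite{SY}: if the sectional curvature lies between two negative constants, the manifold is quasi-projective and can be compactified by adding finitely many points. This conclusion is complex analytic, so one may ask whether it is enough to pinch the holomorphic bisectional curvature. To our knowledge this has remained open.

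The proof of Siu and Yau has two steps. Busemann functions first show that the ends are hyperconcave, that is, they carry proper strictly plurisubharmonic functions tending to $-\infty$. The ends are then filled in. The second step was generalized by Nadel--Tsuji \cite{NT}, Nadel \cite{Na} and Marinescu--Dinh \cite{MD}, who all assume concavity. Marinescu and Yeganefar \cite{MY} allowed a strongly pseudoconvex boundary, keeping the hypothesis on sectional curvature. In another direction, Mok and Zhong \cite{MZ} proved quasi-projectivity for finite volume, bounded curvature, negative Ricci curvature and finite topological type; see also Mok \cite{Mo} and Yeung \cite{Ye}. Their hypotheses allow products of punctured curves, whose ends are not concave.

Under a hypothesis on bisectional curvature, Cartan--Hadamard geometry is unavailable, and the universal covering need not even be Stein \cite{NS}. We replace the Busemann function by the logarithm of the volume $V(x)$ of the geodesic ball of radius $1$ centred at $x$.

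Let $R$ be the curvature tensor, and for a unit vector $v$ of type $(1,0)$ consider the Hermitian form $Q_v(u)=-R(u,\bar u,v,\bar v)$. We say that condition $(C_k)$ holds on a set if there is $a>0$ such that, for all unit vectors $v$ over this set,
\begin{equation}\tag{$C_k$}
Q_v\ge0,\qquad Q_v(v)\ge a,\qquad Q_v\text{ has at least $k$ eigenvalues}\ \ge a .
\end{equation}
In dimension $n$, condition $(C_n)$ says that the bisectional curvature is at most $-a$. Both of our applications rest on the following theorem.

\begin{theorem}\label{thin}
Let $M$ be a complete noncompact K\"ahler manifold with bounded sectional curvature, which satisfies $(C_k)$ outside a compact set. There exist positive constants $\varepsilon,c,C$ and a smooth function $\psi$ on $\{V<\varepsilon\}$ such that $|\psi-\log V|\le C$ and $\ddb\psi$ has at least $k$ eigenvalues $\ge c$ at every point.
\end{theorem}

The first application answers the question above.

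\begin{theorem}\label{points}
Let $M$ be a connected complete noncompact K\"ahler manifold of dimension $n\ge2$ and of finite volume. Suppose that outside a compact set its bisectional curvature lies between two negative constants.
\begin{enumerate}
\item $M$ has finitely many ends. It is the regular locus of a compact normal complex space $\widehat M$, obtained by adding one point at each end.
\item If the Ricci curvature is negative everywhere, in particular if the pinching holds on all of $M$, then $M$ is quasi-projective and $\widehat M$ is Moishezon.
\end{enumerate}
\end{theorem}

This applies to manifolds which have no complete metric of pinched negative sectional curvature (Remark \ref{example}). It also gives an obstruction to pinched bisectional curvature, to be compared with that of Seshadri and Zheng \cite{SZ} for products.

\begin{cor}\label{affine}
Let $M$ be a connected quasi-projective manifold of dimension at least $2$ with a nonconstant holomorphic function, for instance an affine manifold. No complete K\"ahler metric on $M$ has pinched negative bisectional curvature outside a compact set.
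\end{cor}

The second application allows the bisectional curvature to vanish in some directions. Pseudoconcavity was established by Andreotti and Grauert \cite{AG1} for the Siegel modular group, and by Borel \cite{Bo} for more general arithmetic groups, using reduction theory. We obtain a counterpart in variable curvature.

\begin{theorem}\label{concave}
Let $M$ be a complete noncompact K\"ahler manifold of dimension $n$, with finite volume and bounded sectional curvature, which satisfies $(C_k)$ outside a compact set. Then $M$ is $(n-k+1)$-concave. In particular $\dim H^j(M,F)<\infty$ for every holomorphic vector bundle $F$ and every $j\le k-2$.
\end{theorem}

The idea of Theorem \ref{thin} is the following. Where $V$ is small, $M$ collapses along the orbits of a nilpotent algebra of Killing fields. We measure the volume of these orbits by the norm of a holomorphic tensor built from the fields and their brackets, and the curvature makes the logarithm of this norm partially plurisubharmonic. The algebra changes from place to place, and its orbits may degenerate. A duality argument shows that a bounded correction of $\log V$ absorbs both effects.

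The local models of collapse are set up in \S2, and Theorem \ref{thin} is proved in \S3. The two applications occupy \S4 and \S5.

\section{Local models of the thin part}

In this section and the next, $(M,g)$ is as in Theorem \ref{thin}, $n=\dim_\C M$ and $q=n-k+1$. For a Hermitian form $H$ we denote by $\tr_qH$ the sum of its $q$ smallest eigenvalues with respect to the metric. It is the minimum of the traces of $H$ on $q$-planes, so it is superadditive in $H$. Condition $(C_k)$ implies
\begin{equation}\label{curv}
\sum_{i=1}^qR(e_i,\bar e_i,v,\bar v)\le-a,\qquad
\sum_{i=1}^rR(e_i,\bar e_i,e_1,\bar e_1)\le-a
\end{equation}
for every unitary frame $(e_i)$, every unit vector $v$ and $1\le r\le n$. These inequalities will be used only through two consequences.
\begin{itemize}
\item[(P1)] If $s$ is a holomorphic section of a direct sum of bundles $(T^{1,0})^{\otimes l}$ with $l\ge1$, then $\tr_q\ddb\log|s|^2\ge a$ wherever $s\ne0$.
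\item[(P2)] Every local complex submanifold of positive dimension has negative Ricci curvature.
\end{itemize}
The first follows from the inequality $\ddb\log|s|^2(e,\bar e)\ge-\langle R(e,\bar e)s,s\rangle/|s|^2$, and the second from the Gauss equation.

By the Bishop--Gromov inequality, the conclusion of Theorem \ref{thin} is unchanged when $g$ is replaced by a uniformly equivalent metric. We may therefore regularize $g$, as in \cite[Lemma 13]{WY}.

\begin{lemma}\label{smooth}
There is a K\"ahler metric uniformly equivalent to $g$ whose curvature has bounded covariant derivatives of all orders, and which satisfies \eqref{curv} outside a compact set, with $a/2$ in place of $a$.
\end{lemma}

\begin{proof}
By Shi's theorem \cite{Sh}, the Ricci flow starting at $g$ exists for a short time. It consists of uniformly equivalent K\"ahler metrics $g_t$ with uniformly bounded curvature, and for $t>0$ all derivatives of the curvature are bounded. Let $\varphi(x,t)$ be the maximum of all the left-hand sides in \eqref{curv} for $g_t$ at $x$. In evolving unitary frames, $(\partial_t-\Delta)R$ is quadratic in $R$. Extending a maximizing frame and vector by parallel transport, we get $(\partial_t-\Delta)\varphi\le C$ in the barrier sense. Choose a smooth compactly supported $\chi$ with $\varphi(\cdot,0)\le-a+\chi$. The Laplacians of $\chi$ are uniformly bounded. The maximum principle for bounded subsolutions along a complete flow of bounded curvature gives $\varphi\le-a+\chi+C't$. Take $t$ small.
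\end{proof}

We use this metric from now on. Let $B_r\subset\C^n$ be the ball of radius $r$ about $0$. A complete K\"ahler metric with these derivative bounds admits holomorphic quasi-coordinates \cite[Theorem 9]{WY}. After multiplying $g$ by a large constant, adjusting $a$ and making linear changes of coordinates, this means the following. For each $x\in M$ there is a local biholomorphism
\[
\pi_x:B_{100}\longrightarrow M,\qquad\pi_x(0)=x,
\]
such that $h_x=\pi_x^*g$ lies between $1/2$ and $2$ times the Euclidean metric, and each derivative of $h_x$ is bounded independently of $x$. We also arrange that the sectional curvature is at most $1$ in absolute value. No continuity of $\pi_x$ in $x$ is needed.

Suppose that $\pi_y(z)=\pi_x(w)$, $|z|+r\le100$ and $|w|+2r\le100$. Lifting radial paths gives a unique holomorphic map
\begin{equation}\label{lift}
\tau:z+B_r\longrightarrow B_{100},\qquad\pi_x\circ\tau=\pi_y,\qquad\tau(z)=w .
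\end{equation}
It is a local isometry from $h_y$ to $h_x$. In particular the set
\[
\Gamma_x=\{\gamma:B_{30}\to B_{100}\text{ holomorphic}:\ \pi_x\circ\gamma=\pi_x,\ |\gamma(0)|\le10\}
\]
is in bijection with the finite set $\pi_x^{-1}(x)\cap\overline B_{10}$. Only the identity has a fixed point. Products and inverses are formed as germs and then extended by \eqref{lift}.

Put $N(x)=\#\Gamma_x$ and $f=-\log N$. By path lifting, each point at distance less than $1$ from $x$ has at least $N(x)$ preimages in $B_{12}$, and each point of $M$ has at most $N(x)$ preimages in $B_1$. Integrating and using Bishop--Gromov, we find
\begin{equation}\label{count}
|f-\log V|\le C,\qquad|f(x)-f(y)|\le C\quad\text{if }d(x,y)\le10 .
\end{equation}

Let $\cH$ be the compact metrizable space of holomorphic maps $B_{30}\to\overline B_{100}$. By Vitali's theorem its topology is that of uniform convergence on any small ball. Let $\mu_x$ be the uniform probability measure on $\Gamma_x\subset\cH$, and set $X(x)=(h_x,\mu_x)$. We denote by $\cX$ the closure of the set of these pairs, for local $C^\infty$ convergence of metrics and weak convergence of measures. It is a compact metrizable space. Let $\cX_0\subset\cX$ be the compact set of limits of sequences $X(x_j)$ with $N(x_j)\to\infty$. Such points $x_j$ leave every compact set, so the metrics occurring in $\cX_0$ satisfy \eqref{curv}, (P1) and (P2).

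\begin{prop}\label{model}
Let $(h,\mu)\in\cX_0$. There is a nilpotent Lie algebra $\fn$ of real holomorphic Killing fields on $(B_{10},h)$ such that, near the identity, $\mu$ is a nonzero Haar measure on the local group $\exp\fn$. Some field in $\fn$ does not vanish at $0$.
\end{prop}

\begin{proof}
Let $(h,\mu)=\lim X(x_j)$ with $N(x_j)\to\infty$. We may assume that $\Gamma_j=\Gamma_{x_j}$ converges to a set $G\subset\cH$ in the Hausdorff sense. Fukaya proved that near the identity such a limit is a local Lie group of isometries with nilpotent Lie algebra (\cite[\S\S3--4]{Fu}; see also \cite[\S2]{Gl}). Call this algebra $\fn$. Its fields are real holomorphic because $G$ consists of holomorphic maps.

The measure $\mu$ is carried by $G$. Near the identity it is left invariant, since the counting measures are, so it is a multiple of Haar measure there. Let $O$ be a closed neighbourhood of the identity. Cover $\cH$ by finitely many sets, say $l$, so small that $\gamma^{-1}\gamma'\in O$ whenever $\gamma,\gamma'\in\Gamma_j$ lie in the same set. One of these sets contains at least $N(x_j)/l$ elements of $\Gamma_j$. Hence $\mu_{x_j}(O)\ge1/l$ and $\mu(O)>0$.

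The same count gives $\gamma_j\in\Gamma_j\sm\{\id\}$ with $\gamma_j\to\id$. Fix a small $\delta>0$. If all the iterates $\gamma_j^i(0)$, $i\ge0$, stayed in $B_\delta$, they would form a finite set permuted by $\gamma_j$. Its Riemannian centre of mass would be a fixed point of $\gamma_j$, which is impossible. Consecutive iterates are at a distance tending to $0$ as $j\to\infty$. Taking the first iterate outside $B_\delta$ and passing to the limit, we obtain $\sigma_\delta\in G$ with $|\sigma_\delta(0)|=\delta$. Along a sequence $\delta\to0$ these elements converge to some $\sigma\in G$ fixing $0$. The elements $\sigma^{-1}\sigma_\delta$ of $G$ tend to the identity and move $0$. This proves the last assertion.
\end{proof}

\section{Plurisubharmonicity of the local volume}

We now prove Theorem \ref{thin}. Lemma \ref{tensor} attaches a holomorphic tensor to the orbits of a local model. Lemma \ref{step} relates its norm to the variation of $f$. Proposition \ref{duality} then produces the bounded correction of $f$, and it only remains to glue.

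Fix $X=(h,\mu)\in\cX_0$ with its algebra $\fn$. Write $\xi'$ for the $(1,0)$ part of a field $\xi\in\fn$. For $\xi_1,\dots,\xi_m\in\fn$, with $m\ge1$, and for $0\le d\le m/2$, set
\[
s_d=\sum_{\sigma\in\mathfrak S_m}\sgn(\sigma)\,
\bigotimes_{i=1}^d\,[\xi_{\sigma(2i-1)},\xi_{\sigma(2i)}]'\ \otimes\bigotimes_{i=2d+1}^m\xi_{\sigma(i)}' .
\]
Then $s(\xi_1,\dots,\xi_m)=(s_d)_d$ is a holomorphic section of $\bigoplus_d(T^{1,0})^{\otimes(m-d)}$, to which (P1) applies. It is alternating and $\R$-multilinear in the $\xi_i$.

The component $s_0$ is the wedge product of the $\xi_i'$. Its relation with convexity of the volume of totally real orbits is known, see Pacini \cite{Pa}. It vanishes when the fields span a complex direction, as they do in the cusps of ball quotients. The brackets make up for this.

\begin{lemma}\label{tensor}
If $\xi_1(z),\dots,\xi_m(z)$ are linearly independent over $\R$, then $s(\xi_1,\dots,\xi_m)$ does not vanish at $z$.
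\end{lemma}

\begin{proof}
The algebra $\fn\otimes\C$ acts by holomorphic vector fields. Let $Z$ be its local orbit through $z$, a complex submanifold, and let $\mathfrak q$ be the isotropy algebra. Since $\fn$ is nilpotent, $\mathfrak q$ acts on $T^{1,0}_zZ=(\fn\otimes\C)/\mathfrak q$ with trace zero. Hence $Z$ carries near $z$ an invariant nowhere vanishing holomorphic volume form $\Theta$. Let $u$ be the logarithm of the ratio of the Riemannian volume form of $Z$ to $|\Theta\wedge\overline\Theta|$. This function is $\fn$-invariant. The form $\Omega=\ddb u$ is minus the Ricci form of $Z$, so it is positive by (P2).

An $\fn$-invariant $1$-form $\vartheta$ satisfies $\xi\,\vartheta(\eta)=\vartheta([\xi,\eta])$, and therefore $d\vartheta(\xi,\eta)=\vartheta([\xi,\eta])$, for $\xi,\eta\in\fn$. Taking $\vartheta=\partial u$ gives
\begin{equation}\label{moment}
\partial u([\xi,\eta]')=\sqrt{-1}\,\Omega(\xi,\eta).
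\end{equation}
Let $2d$ be the rank of $\Omega$ on the real span of the $\xi_i(z)$. After a real change of basis, the first $2d$ vectors are in standard symplectic position and the others span the kernel. This kernel is isotropic for a positive $(1,1)$-form, hence totally real. So $\xi'_{2d+1}(z),\dots,\xi_m'(z)$ are independent over $\C$.

All the vectors in $s_d(z)$ are tangent to $Z$, and we may apply $\partial u$ to the first $d$ factors. By \eqref{moment}, the result is a nonzero multiple of $\xi'_{2d+1}(z)\wedge\dots\wedge\xi'_m(z)$, the empty product being $1$. Thus $s_d(z)\ne0$.
\end{proof}

To deal with degenerate orbits, put
\[
\fh_z=\{\xi\in\fn:\xi(z)=0\},\qquad\norm{\xi}_z^2=|\xi(z)|^2+|\nabla\xi(z)|^2 .
\]
Along a path the pair $(\xi,\nabla\xi)$ satisfies a linear differential equation, since $\nabla_e\nabla\xi=R(e,\xi)$. The $\norm{\cdot}_z$ with $|z|\le1$ are therefore Euclidean norms on $\fn$, equivalent to each other with constants independent of $X$.

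\begin{lemma}\label{isotropy}
Each $\fh_z$ is central in $\fn$, and only countably many subspaces of $\fn$ occur as an $\fh_z$. If $|z|\le1$ and $\xi\in\fh_0\cap\fh_z$, then $\norm{\xi}_z=\norm{\xi}_0$.
\end{lemma}

\begin{proof}
The flow of $\xi\in\fh_z$ fixes $z$ and preserves $\norm{\cdot}_z$. So $\operatorname{ad}\xi$ is both skew-symmetric and nilpotent, and it vanishes.

Let $\mathfrak z$ be the centre of $\fn$. The evaluation map $\mathfrak z\otimes\C\to T_z^{1,0}$ depends holomorphically on $z$. We claim that its kernel is $\fh_z\otimes\C$. Otherwise there are $\xi,\eta\in\mathfrak z$ with $\xi(z)=-J\eta(z)\ne0$. Then $s(\xi,\eta)$ vanishes at $z$, contrary to Lemma \ref{tensor}. The loci where the evaluation has a given rank are countable unions of connected complex submanifolds. On each submanifold the kernel defines a holomorphic map to a complex Grassmannian with values in its real points. Such a map is constant, which proves countability.

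Finally, $0$ and $z$ are joined by a geodesic of length at most $\sqrt2<\pi$, which has no conjugate points. Along it, $\xi\in\fh_0\cap\fh_z$ is a Jacobi field vanishing at both ends. So $\xi$ vanishes on the geodesic, and $\nabla\xi$ is parallel along it.
\end{proof}

We define three functions on $\cX_0$. Let $m(X)=\dim\fn/\fh_0$, which is positive by Proposition \ref{model}. The Haar measure $\mu$ induces a Lebesgue measure on $\fn$. Let $\alpha(X)$ be the logarithm of the measure of the cube spanned by a $\norm{\cdot}_0$-orthonormal basis. Choose an orthonormal basis $\xi_1,\dots,\xi_m$ of the orthogonal complement of $\fh_0$, and set
\[
s_X=s(\xi_1,\dots,\xi_m),\qquad\beta(X)=\log|s_X(0)| .
\]
The section $s_X$ is well defined up to sign. By Lemma \ref{tensor} the function $\beta$ is finite. It is bounded above, because $|[\xi,\eta](0)|\le\norm{\xi}_0\norm{\eta}_0$.

These functions need not be continuous, but they are Borel. Indeed, let $\mu^{(l)}$ be the image of $\mu$ under the map $\gamma\mapsto l\,(\gamma(0),d\gamma(0)-\id)$. The dimension of $\fn$ is the only integer $r$ for which $l^r\mu^{(l)}$ has a nonzero vague limit as $l\to\infty$. This limit is the above Lebesgue measure, placed on the space of $1$-jets of $\fn$ at $0$. It depends on $X$ in a Borel way, and $m,\alpha,\beta$ are computed from it and from the $1$-jet of $h$ by linear algebra.

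Next we compare neighbouring models. Let $\cT$ be the set of all limits $(X,z,X',t)$ of sequences
\[
\big(X(x_j),\ z_j,\ X(y_j),\ f(y_j)-f(x_j)\big)
\]
in which $N(x_j)\to\infty$, $|z_j|=1$ and $y_j=\pi_{x_j}(z_j)$. By \eqref{count}, $\cT$ is a compact subset of $\cX_0\times\partial B_1\times\cX_0\times\R$.

\begin{lemma}\label{step}
The function $D=\alpha(X)-\alpha(X')+t$ is bounded on $\cT$. Let $(X,z,X',t)\in\cT$, and let $\fn$ be the algebra of $X$. Then $m(X')=\dim\fn/\fh_z$. If $\fh_z=\fh_0$, then
\begin{equation}\label{cocycle}
\log|s_X(z)|=\beta(X')+D .
\end{equation}
\end{lemma}

\begin{proof}
Write $X=(h,\mu)$ and $X'=(h',\mu')$. Let $\tau_j$ be the map \eqref{lift} with $\pi_{x_j}\circ\tau_j=\pi_{y_j}$ and $\tau_j(0)=z_j$. A subsequence converges to a holomorphic local isometry $\tau$ from $h'$ to $h$ with $\tau(0)=z$. Near the identity, conjugation by $\tau_j$ identifies $\Gamma_{y_j}$ with $\Gamma_{x_j}$. Their points have masses $e^{f(y_j)}$ and $e^{f(x_j)}$. So near the identity conjugation by $\tau$ takes $\mu'$ to $e^t\mu$, and it identifies the algebra of $X'$ with $\fn$. This gives the formula for $m(X')$.

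Let $\sigma$ be a multivector of top degree in $\fn$ with $\norm{\sigma}_0=1$. The volume of $\sigma/\norm{\sigma}_z$ for $e^t\mu$ is $e^{\alpha(X')}$. Hence $\norm{\sigma}_z=e^D$, and $D$ is bounded.

Suppose that $\fh_z=\fh_0$. By Lemma \ref{isotropy} the two norms agree on this subspace. So the class of $\xi_1\wedge\dots\wedge\xi_m$ in $\Lambda^m(\fn/\fh_z)$ has norm $e^D$ for $\norm{\cdot}_z$. The value of $s(\xi_1,\dots,\xi_m)$ at $z$ depends only on this class, and does so linearly, because the fields of $\fh_z$ are central and vanish at $z$. This proves \eqref{cocycle}.
\end{proof}

Call a smooth function $u$ on $\overline B_1$ \emph{admissible} for $X=(h,\mu)$ if $\tr_q\ddb u>0$ on $\overline B_1$ with respect to $h$. Let $\cU$ be the set of finite sums
\[
U_X(z)=\sum_i\varphi_i(X)\,u_i(z)
\]
such that $U_X$ is admissible for every $X\in\cX$, where $\varphi_i\in C(\cX)$ and the $u_i$ are real polynomials on $\R^{2n}$ vanishing at $0$. It is a convex cone containing $|z|^2$.

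We shall use the regularized maximum \cite[Lemma I.5.18]{De}. Its Levi form dominates a convex combination of the Levi forms of its arguments, so it preserves lower bounds for $\tr_q$. The next proof uses the Hahn--Banach theorem in the manner of Sullivan \cite{Su} and Harvey--Lawson \cite{HL}.

\begin{prop}\label{duality}
There exist $b\in C(\cX)$ and $U\in\cU$ such that
\[
t+b(X')-b(X)-U_X(z)>0\qquad\text{for all }(X,z,X',t)\in\cT .
\]
\end{prop}

\begin{proof}
Suppose not. The functions $w=U_X(z)+b(X)-b(X')$ form a convex cone in $C(\cT)$, and no function $t-w$ lies in the open cone of positive functions. By Hahn--Banach there is a probability measure $\lambda$ on $\cT$ with $\int(t-w)\,d\lambda\le0$ for all $w$. Scaling $w$, we get
\begin{equation}\label{sep}
\int t\,d\lambda\le0,\qquad\int w\,d\lambda\ge0\quad\text{for all }w .
\end{equation}
Take $U=\epsilon|z|^2$ and let $\epsilon\to0$. Since $b$ is arbitrary, $X$ and $X'$ have the same law $\nu$ under $\lambda$. Disintegrate $\lambda=\int\lambda_X\,d\nu(X)$ over the first coordinate.

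\smallskip\noindent\emph{Step 1: a mean value inequality.}
Let $u$ be a polynomial with rational coefficients. The set of $X$ for which $u$ is admissible is open. If a continuous $\varphi\ge0$ vanishes outside this set, then $\varphi(X)(u(z)-u(0))+\epsilon|z|^2$ belongs to $\cU$. There are countably many such $u$, so \eqref{sep} shows that for $\nu$-almost every $X$,
\[
\int u(z)\,d\lambda_X\ge u(0)
\]
for all those which are admissible for $X$. By $C^2$ approximation this holds for every function admissible for $X$.

Fix such an $X$. Let $s$ be a holomorphic tensor as in (P1), defined near $\overline B_1$, with $s(0)\ne0$. There is $c_0>0$, depending only on $a$ and $n$, such that the regularized maximum of $\log|s|-c_0|z|^2$ and $|z|^2-L$ is admissible for every constant $L$. Letting $L\to\infty$ and recalling that $|z|=1$ on $\cT$, we obtain
\begin{equation}\label{jensen}
\int\log|s(z)|\,d\lambda_X\ge\log|s(0)|+c_0 .
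\end{equation}

\smallskip\noindent\emph{Step 2: the isotropy does not change.}
If $\xi\in\fn\sm\fh_0$, then \eqref{jensen} for $s=\xi'$ shows that $\xi(z)\ne0$ almost everywhere for $\lambda_X$. Choose one such $\xi$ in each of the countably many isotropy algebras not contained in $\fh_0$. It follows that $\fh_z\subset\fh_0$ almost everywhere. By Lemma \ref{step}, $m(X')\ge m(X)$ almost everywhere for $\lambda$. The two sides have the same law, so they are equal. Hence $\fh_z=\fh_0$ almost everywhere.

\smallskip\noindent\emph{Step 3: integration.}
Apply \eqref{jensen} to $s_X$ and use \eqref{cocycle}. For almost every $X$,
\[
\int\beta(X')\,d\lambda_X\ge\beta(X)+\kappa(X),\qquad\text{where}\quad\kappa(X)=c_0-\int D\,d\lambda_X .
\]
The function $\kappa$ is bounded. Since $\beta$ need not be integrable, we pass to the bounded function $\beta_L=\max(\beta,-L)$. We have $\int\beta_L(X')\,d\lambda_X\ge\max(\beta(X)+\kappa(X),-L)$. The equality of the two laws gives
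\[
0\ge\int\big(\max(\beta+\kappa,-L)-\max(\beta,-L)\big)\,d\nu .
\]
The integrand is bounded by $|\kappa|$ and tends to $\kappa$ as $L\to\infty$. Thus $\int D\,d\lambda\ge c_0$.

On the other hand, $\alpha(X)-\alpha(X')=D-t$ is bounded. If $\alpha_L$ is the truncation of $\alpha$ to $[-L,L]$, then $\alpha_L(X)-\alpha_L(X')$ has the same bound and has integral zero. Dominated convergence gives $\int t\,d\lambda=\int D\,d\lambda\ge c_0$, which contradicts \eqref{sep}.
\end{proof}

We finish by a gluing in the style of Richberg \cite{Ri}.

\begin{proof}[Proof of Theorem \ref{thin}]
We may assume that $\inf V=0$. Put $F(x)=f(x)+b(X(x))$. By Proposition \ref{duality} and compactness, there are $\delta>0$ and $N_0$ with the following property. If $N(x)\ge N_0$, the function $W_x=F(x)+\delta+U_{X(x)}$ on $\overline B_1$ satisfies
\begin{equation}\label{bump}
W_x(0)=F(x)+\delta,\qquad W_x\le F\circ\pi_x\quad\text{on }\partial B_1 .
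\end{equation}
Since $\cX$ is compact, the $W_x$ have a common Lipschitz constant $A$, the differences $W_x-f(x)$ are uniformly bounded, and $\tr_q\ddb W_x\ge c_1$ for some $c_1>0$.

By \eqref{count} we can choose $\varepsilon$ so that $N\ge N_0$ within distance $10$ of $\{V<2\varepsilon\}$. On the latter set define
\[
\psi_0(y)=\sup\{W_x(z):\ |z|\le1,\ \pi_x(z)=y\} .
\]
Then $\psi_0-\log V$ is bounded. Fix $0<\eta<1/2$ with $3A\eta\le\delta/2$. Suppose that $\pi_x(z)=y$ and $1-\eta\le|z|\le1$, and put $y^*=\pi_x(z/|z|)$. By path lifting, $y=\pi_{y^*}(w)$ with $|w|\le2\eta$. From \eqref{bump} we get
\begin{equation}\label{edge}
W_x(z)\le F(y^*)+A\eta\le W_{y^*}(w)-\delta+3A\eta\le\psi_0(y)-\delta/2 .
\end{equation}
So the supremum may be restricted to $|z|<1-\eta$, and path lifting shows that $\psi_0$ is locally Lipschitz.

The sets $\{\pi_x(z):|z|<1,\ W_x(z)>\psi_0(\pi_x(z))-\delta/4\}$ are open, lie within distance $2$ of $x$, and cover the closed set $\{V\le\varepsilon\}$. Choose a subcover whose set of centres $\Sigma$ is locally finite in $M$. For $V(y)<\varepsilon$, let $\psi(y)$ be the regularized maximum, with parameter $\delta/16$, of the finite family
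\[
\big(W_x(z):\ x\in\Sigma,\ |z|<1,\ \pi_x(z)=y\big).
\]
By \eqref{edge}, the terms with $|z|\ge1-\eta$ are at least $\delta/4$ below the largest one, so they can be omitted. Thus $\psi$ is locally the regularized maximum of finitely many smooth branches of functions $W_x\circ\pi_x^{-1}$. It is smooth, $\psi-\log V$ is bounded, and $\tr_q\ddb\psi\ge c_1$. The $n-q+1=k$ largest eigenvalues of $\ddb\psi$ are therefore at least $c_1/q$.
\end{proof}

\section{Compactification by finitely many points}

A complex manifold $E$ of dimension at least $2$, with a smooth proper strictly plurisubharmonic function $\psi:E\to(-\infty,d)$, is called a hyperconcave end. We use the following filling theorem, which includes dimension $2$. Its proof derives peak functions from a Poincar\'e inequality at infinity for $(0,1)$-forms.

\begin{theorem}[Marinescu--Dinh {\cite[Theorem 1.2]{MD}}]\label{fill}
Such a manifold $E$ is an open subset of a normal Stein space $\widehat E$ with isolated singularities, in such a way that for every $d'<d$ the set $(\widehat E\sm E)\cup\{\psi\le d'\}$ is a compact neighbourhood of $\widehat E\sm E$.
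\end{theorem}

We fill the ends one at a time, as is done for cusps in \cite{MD,MY}. The finiteness of the added set is deduced there from a Stein covering. Here it will come directly from the metric.

\begin{proof}[Proof of Theorem \ref{points}]
The bisectional curvature determines the curvature tensor, so the sectional curvature is bounded. Theorem \ref{thin} applies with $k=n$. The volume is finite, so $V\to0$ at infinity. Hence $\psi$ is defined and strictly plurisubharmonic outside a compact set, and tends to $-\infty$ at infinity. Let $d$ be a sufficiently negative regular value. The set $\{\psi<d\}$ has compact complement and compact smooth boundary, so it has finitely many components. Let $E$ be an unbounded one. Take $\widehat E$ as in Theorem \ref{fill}, discarding any component which misses $E$. The set $P=\widehat E\sm E$ is compact and contains $\Sing\widehat E$, which is therefore finite.

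We claim that $P=\Sing\widehat E$. Suppose not. Choose a holomorphic map $\Phi:\widehat E\to\C^r$ which embeds a neighbourhood of $P$. The function
\[
\theta=|\Phi|^2+\sum_{p\in\Sing\widehat E}\log|\Phi-\Phi(p)|
\]
attains its maximum over $P$ at a regular point $p_0$, near which it is smooth and strictly plurisubharmonic. In coordinates centred at $p_0$, write
\[
\theta(z)=\theta(0)+\operatorname{Re}\ell(z)+H(z)+o(|z|^2),
\]
where $\ell$ is a holomorphic polynomial vanishing at $0$ and $H$ is a positive definite Hermitian form. For a small closed ball $\overline B$ about $0$ we have
\[
P\cap\overline B\cap\{\operatorname{Re}\ell\ge0\}=\{0\}.
\]
If $\ell\equiv0$, we replace $\ell$ by $z_1$, and this equality still holds.

For small $\epsilon\ge0$ the sets $\{\ell=\epsilon\}\cap\partial B$ lie in a fixed compact subset of $E$. For $\epsilon>0$ the hypersurface $\{\ell=\epsilon\}\cap\overline B$ misses $P$, and it has dimension $n-1\ge1$. The function $\rho=\sum_i|\partial/\partial z_i|_g^2$ is plurisubharmonic off $P$, because the bisectional curvature is negative on $E$. By the maximum principle, $\rho$ is bounded on these hypersurfaces independently of $\epsilon$. Since $\ell$ is an open map, $\rho$ is also bounded on $(\{\ell=0\}\cap B)\sm\{0\}$. This set contains a path of finite Euclidean length tending to $0$. The path has finite length for $g$ and leaves every compact subset of $M$. This contradicts completeness and proves the claim.

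Adding the finite sets $P$ to $M$ gives a compact normal space $\widehat M$ with regular locus $M$. A normal point has a basis of connected punctured neighbourhoods, so the added points correspond bijectively to the ends of $M$. This proves (1).

Assume now that the Ricci curvature is negative everywhere. It is then bounded above by a negative constant, so the canonical bundle $K_M$ is uniformly positive. The $L^2$ estimates on complete K\"ahler manifolds \cite[Ch.~VIII]{De} give, for any two points and all large $l$, sections of $K_M^l$ with prescribed $1$-jets at these points.

Let $Y\to\widehat M$ be a resolution which is an isomorphism over $M$. Every section of $K_M^l$ is meromorphic on $Y$. Indeed, near an added point we may divide it by a nonzero form $(du_1\wedge\dots\wedge du_n)^{\otimes l}$, with $u_i$ local holomorphic functions on $\widehat M$. The quotient extends meromorphically across that point by Levi's theorem.

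For a finite-dimensional space $\Lambda\subset H^0(M,K_M^l)$, let $Z(\Lambda)\subset M\times M$ consist of the pairs of distinct points at which $\Lambda$ fails to interpolate arbitrary values, together with the pairs $(x,x)$ at which it fails to generate $1$-jets. This set is closed in $M\times M$ and constructible in the compact manifold $Y\times Y$. Such sets satisfy the descending chain condition. Their intersection is empty, and if $\Lambda_1,\Lambda_2$ have degrees $l_1,l_2$, then
\[
Z(\Lambda_1^{l_2}+\Lambda_2^{l_1})\subset Z(\Lambda_1)\cap Z(\Lambda_2).
\]
Hence $Z(\Lambda)=\varnothing$ for some $\Lambda$. We obtain an injective immersion of $M$ into a projective space, which is meromorphic on $Y$. By the theorems of Remmert and Chow, the closure of its image is a projective variety of dimension $n$. The lift of $M$ to the normalization is injective, hence an open embedding. Its image is open and constructible, hence Zariski open. Thus $M$ is quasi-projective and $\widehat M$ is Moishezon.
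\end{proof}

\begin{proof}[Proof of Corollary \ref{affine}]
Write $M$ as the complement of a normal crossing divisor in a projective manifold, and suppose that such a metric $g$ exists. In small polydiscs along the divisor, the Ahlfors--Schwarz lemma applied to the coordinate discs and punctured discs bounds $g$ by a multiple of the product Poincar\'e metric. So $g$ has finite volume and Theorem \ref{points} applies. Every holomorphic function on $M$ extends to the compact normal space $\widehat M$ and is constant, a contradiction.
\end{proof}

\begin{remark}\label{example}
Here are examples not covered by the Siu--Yau theorem. Let $M_0$ be a smooth noncompact arithmetic ball quotient of dimension $n\ge2$, with Baily--Borel compactification $\widehat M_0$. Let $M_1$ be a smooth compact ball quotient of dimension $2n$. Intersect $2n$ general hypersurfaces of large degree in $\widehat M_0\times M_1$, and let $M$ be the part lying in $M_0\times M_1$, with the induced metric.

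The projection $M\to M_1$ is an immersion, because the matrices of size $2n\times n$ and rank less than $n$ have codimension $n+1$. By the Gauss equation, $M$ has negative bisectional curvature. Each end of $M$ is the graph of a holomorphic map to $M_1$ defined near a cusp point of $\widehat M_0$. By the Cauchy estimates in quasi-coordinates, the metric there is asymptotic to that of $M_0$, with all derivatives. So $M$ is complete, of finite volume, and has pinched negative bisectional curvature.

The Lefschetz theorem for quasi-projective manifolds \cite{GM} gives $\pi_1(M)=\pi_1(M_0)\times\pi_1(M_1)$. This group has elements of infinite order whose centralizers contain nonabelian free groups. Hence $M$ has no complete Riemannian metric of pinched negative sectional curvature.
\end{remark}

\section{Pseudoconcavity in nonpositive curvature}

\subsection{Concave manifolds}
An $n$-dimensional complex manifold $M$ is \emph{$q$-concave} if it has a smooth function $\varphi$ whose superlevel sets $\{\varphi\ge d\}$, $d>\inf\varphi$, are compact, and whose Levi form has at least $n-q+1$ positive eigenvalues outside a compact set. The finiteness theorem of Andreotti and Grauert \cite{AG2} then gives $\dim H^j(M,F)<\infty$ for every holomorphic vector bundle $F$ and $j\le n-q-1$.

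\begin{proof}[Proof of Theorem \ref{concave}]
Since the volume is finite, the function $\psi$ of Theorem \ref{thin} is defined outside a compact set and tends to $-\infty$ at infinity. Any smooth function on $M$ which agrees with $\psi$ outside a compact set satisfies the definition with $q=n-k+1$.
\end{proof}

\subsection{Quotients of the Siegel space}
The tangent space of the Siegel upper half-space of degree $r$ is the space of complex symmetric $r\times r$ matrices, and $Q_v(u)$ is a positive constant times $\norm{v\bar u}^2$. For $v\ne0$ we have $Q_v(v)>0$, and the kernel of $Q_v$ has dimension at most $r(r-1)/2$. So $(C_r)$ holds, and Theorem \ref{concave} gives $r$ positive Levi eigenvalues on every smooth quotient of finite volume. The number $r$ is also the codimension of the boundary in the Satake compactification.

\begin{remark}
This example suggests that $(C_k)$ should lead to a normal compactification whose boundary has codimension at least $k$. We have proved this only for $k=n$. We also do not determine the analytic type of the singular points of $\widehat M$.
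\end{remark}

\end{document}
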